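\documentclass[12pt]{article}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\newenvironment{definition}{\begin{defi}\rm}{\end{defi}}

\newcommand{\FF}{\mathbb{F}_2}
\newcommand{\Ax}{\mathrm{Ax}}
\newcommand{\hv}{h_{\mathrm{vol}}}

\title{The minimal volume entropy of surface groups.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

{\bf Abstract.} Let $\Gamma$ be the fundamental group of a closed hyperbolic surface, orientable or not. We prove that the classical generators minimise the volume entropy of $\Gamma$ among all finite generating sets, and that they minimise the size of every ball. The minimum is attained only by the geometric presentations with the least number of generators. This solves a problem of de la Harpe and proves a conjecture of Los.

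\section{Introduction}

A finite generating set $X$ of a group $\Gamma$ defines a word metric. If $B_X(m)$ is the ball of radius $m$ about the identity, the {\em volume entropy} of $X$ is
$$\hv(\Gamma,X)=\lim_{m\to\infty}\frac1m\log|B_X(m)|.$$
In Riemannian geometry, minimising the entropy at fixed volume selects the hyperbolic metrics [BCG]. One may ask which generating sets are selected by the same principle. For a free group of rank $n$ the minimum is $\log(2n-1)$, and it is given by a basis. For a hyperbolic group a minimum exists, by a theorem of Fujiwara and Sela [FS], but their proof does not identify it.

In this paper $\Gamma=\pi_1(\Sigma)$, where $\Sigma$ is a closed surface with $\chi(\Sigma)<0$, and $n=2-\chi(\Sigma)\geq3$ is the rank of $\Gamma$. A presentation of $\Gamma$ is {\em geometric} when its Cayley 2-complex is a plane. We call $X$ {\em minimal geometric} if, up to adding or removing inverses and the identity, it is the generating set of a geometric presentation with $n$ generators. Such a presentation describes $\Sigma$ as a $2n$-gon with its sides glued in pairs and all its vertices identified. The classical presentations are examples. All these generating sets have the same Cayley graph, the 1-skeleton of the tiling of $\mathbb H^2$ by regular $2n$-gons with $2n$ tiles at each vertex. We write $b_m$ for the size of its ball of radius $m$. Its entropy is $\log\lambda_n$, where $\lambda_n$ is the largest real root of
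$$x^n-(2n-2)(x^{n-1}+\dots+x)+1$$
(see [CW], [FP], [AJLM]).

Using Bowen-Series like maps, Los [Los] proved that the minimal geometric presentations have the least entropy among geometric presentations. He conjectured that they have the least entropy among all presentations. For orientable surfaces this is Open problem VII.16 in de la Harpe's book [dlH]. In genus $g$, the classical lower bound for the growth rate $\exp(\hv)$ is $4g-3$ [dlH, VII.15]. Fujiwara, Kim and Tanaka [FKT] recently raised it to $4g-1-\frac2{2g-1}$, and showed that some set of $2g$ generators realises the minimum. The conjectured value $\lambda_{2g}$ is exponentially close to $4g-1$.

We prove the conjecture for all surfaces, and we determine the cases of equality.

\begin{theorem}\label{main}
Every finite generating set $X$ of $\Gamma$ satisfies
$$\hv(\Gamma,X)\geq\log\lambda_n ,$$
with equality if and only if $X$ is minimal geometric.
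\end{theorem}

The comparison holds at each radius, and it comes with an explicit gap. Let $\mu_n$ be the positive root of $x^{n-1}-(2n-2)(x^{n-2}+\dots+x+1)$.

\begin{theorem}\label{balls}
Let $X$ be a finite generating set of $\Gamma$.\\
1. $|B_X(m)|\geq b_m$ for all $m\geq0$. If $X$ is not minimal geometric, the inequality is strict for all $m\geq n$.\\
2. If $X$ contains no minimal geometric generating set, then $\hv(\Gamma,X)\geq\log\mu_n>\log\lambda_n$.
\end{theorem}

The same generating sets also minimise the edge-isoperimetric constant (Corollary \ref{cheeger}).

As in [dlH] and [FKT], the problem reduces to sets of $n$ generators (section 2). The bound of [FKT] comes from covering the Cayley graph by the forests that the Freiheitssatz provides. In our terms, this shows that a finite subgraph with $c$ independent cycles has at least $nc$ edges. We show that it has more than $(2n-1)c$ edges, unless the presentation is geometric (section 4). An elementary count then gives the two theorems (section 5). The main new ingredient is a unique product property ``with multiplicity two'' for free groups and surface groups (section 3). The non-orientable surface with $n=3$ needs an additional argument at that point, which is given in the Appendix.

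\section{Some properties of generating sets of minimal size.}

Recall that the subgroups of infinite index in $\Gamma$ are free, that the abelian subgroups are cyclic, and that $H_1(\Gamma;\FF)$ has dimension $n$. The first lemma is classical (compare [dlH, VII.15] and [FKT]).

\begin{lemma}\label{indep}
Let $y_1,\dots,y_k\in\Gamma$ be linearly independent in $H_1(\Gamma;\FF)$. Either they freely generate a free group, or $k=n$ and they generate $\Gamma$.
\end{lemma}

{\em Proof.} Let $H$ be the subgroup they generate. If $H$ has finite index $d$, then $2+d(n-2)=\dim H_1(H;\FF)\leq k\leq n$, so $d=1$ and $k=n$. Otherwise $H$ is free. It maps onto $\FF^k$, so its rank is $k$ and the $y_i$ form a basis. $\square$

\medskip
We use two known theorems.

\medskip
(N) {\em Any two epimorphisms from the free group $F_n$ onto $\Gamma$ differ by an automorphism of $F_n$.} This is a case of Louder's theorem [Lou, Theorem 1.1], which extends work of Zieschang [Zie]; see also [Dut].

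\medskip
(W) {\em If $w$ is cyclically reduced, no non-empty proper subword of $w$ is trivial in $\langle x_1,\dots,x_n\mid w\rangle$.} This is due to Weinbaum [We].

\medskip
Let $x_1,\dots,x_n$ generate $\Gamma$. Let $\mathcal G$ be their Cayley graph, with an edge $(h,i)$ of {\em label} $i$ from $h$ to $hx_i$. By (N), $\Gamma=\langle x_1,\dots,x_n\mid w\rangle$, where $w$ is a cyclically reduced automorphic image of the classical relator. An automorphism of $F_n$ is induced by a homotopy equivalence of the rose, so the presentation complex $K$ is homotopy equivalent to $\Sigma$.

Let $R=\FF[\Gamma]$ and let $\Delta\subset R$ be the augmentation ideal. The ring $R$ has no zero divisors, since $\Gamma$ is locally indicable. The 1-chains of $\mathcal G$ are the row vectors in $R^n$. Let $r=(r_1,\dots,r_n)$ be the boundary of a 2-cell of the universal cover $\widetilde K$, and let $\xi$ be the column vector with entries $x_i-1$.

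\begin{lemma}\label{exact}
1. The map $z\mapsto zr$ is an isomorphism from $R$ onto the space of 1-cycles of $\mathcal G$.\\
2. A column vector $a\in R^n$ satisfies $ra=0$ if and only if $a\in\xi R$.\\
3. $r_1R+\dots+r_nR=\Delta$, and the $r_i$ form a basis of $\Delta/\Delta^2\cong H_1(\Gamma;\FF)$.\\
4. A non-zero 1-cycle contains at least two edges of each label. In particular $\mathcal G$ has girth at least $2n$.
\end{lemma}

{\em Proof.} Item 1 holds because $\widetilde K$ is contractible. The cochain complex of $K$ with coefficients in $R$ is $R\xrightarrow{\ \xi\ }R^n\xrightarrow{\ r\ }R$. Its cohomology is $H^*(\Gamma;R)=H^*_c(\mathbb R^2;\FF)$. This vanishes in degree 1, which is item 2. In degree 2 it is $\FF$, necessarily with the trivial action, so $\sum r_iR=\Delta$. The $r_i$ therefore span the $n$-dimensional space $\Delta/\Delta^2$. Finally, if $z\neq0$ then $zr_i$ is a non-zero element of $\Delta$, so it has at least two terms. $\square$

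\medskip
We regard elements of $R$ as finitely supported functions on $\Gamma$, and set
$$D_i=\{g^{-1}: r_i(g)\neq0\}.$$
Then $|D_i|\geq2$, and
\begin{equation}\label{coef}
\text{the coefficient of the edge }(h,i)\text{ in }zr\text{ is }\sum_{g\in hD_i}z(g).
\end{equation}
One can think of $hD_i$ as the set of 2-cells attached along $(h,i)$.

\begin{lemma}\label{quad}
If $|D_i|=2$ for all $i$, then $\{x_1,\dots,x_n\}$ is minimal geometric.
\end{lemma}

{\em Proof.} By (W) the boundary of a 2-cell is an embedded loop, so $|D_i|$ is the number of occurrences of $x_i^{\pm1}$ in $w$. Hence $K$ is obtained from a closed surface $\Sigma'$, a polygon with paired sides, by identifying its $v\geq1$ vertices. Thus $\Gamma\cong\pi_1(\Sigma')*F_{v-1}$. As $\Gamma$ has one end, $v=1$ and $K$ is a surface. $\square$

\section{Aligned sets and a unique product property.}

A subset of a group is called {\em cyclic} if it lies in a left coset of a cyclic subgroup. This section is devoted to the following statement.

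\begin{theorem}\label{up}
Let $G$ be a free group or the fundamental group of a closed hyperbolic surface. Let $A,D\subset G$ be finite and non-empty, with $D$ not cyclic. Then there are $g\in A$ and $h\neq h'$ in $G$ such that
$$A\cap hD=A\cap h'D=\{g\}.$$
\end{theorem}

The existence of one such $h$ is the usual unique product property. What we need is two translates meeting $A$ at the {\em same} point. The proof begins with a farthest point argument, as in the work of Delzant [De] and Bowditch [Bow] on unique products. It continues with a Euclidean algorithm of the kind familiar from Rauzy induction.

We say that $d\in D$ is {\em private} for $g\in A$ if $g^{-1}A\cap d^{-1}D=\{1\}$, that is, if $A\cap gd^{-1}D=\{g\}$. A counterexample to Theorem \ref{up} is called a {\em bad pair}. In a bad pair, each $g\in A$ has at most one private element, and so $|A|\geq2$.

\subsection{From a bad pair to a trap.}

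Let $G$ act freely by isometries on a tree $T$. In this section $T$ can be taken to be the Cayley tree of a free group, with edges of length one and including their interior points. The arguments are written so that they also apply to the non-archimedean tree of the Appendix.

We write $|x-y|$ for the distance in $T$. A {\em direction} at $x$ is a class of points of $T-\{x\}$, where $y$ and $y'$ are equivalent when $x\notin[y,y']$. Each $u\neq1$ has an oriented axis $\Ax(u)$ and a translation length $\|u\|>0$. The following facts are standard [Ch, Chapter 3].

\medskip
(T1) $[x,ux]\cap[x,u^{-1}x]$ is the segment from $x$ to $\Ax(u)$. If it has length $\delta$, then $|x-ux|=\|u\|+2\delta$.

\smallskip
(T2) Let $J$ be a non-degenerate oriented segment. Suppose that $J$ and $uJ$ lie in a common segment, with the same orientation, and that $uJ$ is ahead of $J$ by $t>0$. Then $J$ is a positively oriented segment of $\Ax(u)$, and $\|u\|=t$.

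\begin{lemma}\label{convex}
Let $z\neq1$ and $o,x,y_1,y_2\in T$, with $zx\in[x,y_1]$ and $z^{-1}x\in[x,y_2]$. Then $|o-y_i|>|o-x|$ for $i=1$ or $i=2$.
\end{lemma}

{\em Proof.} Let $\delta$ be the distance from $x$ to $\Ax(z)$. By (T1), $[x,y_1]\cap[x,y_2]$ has length $\delta$. So for some $i$ the segment $[x,y_i]\cap[x,o]$ has length at most $\delta$. Then $|o-y_i|\geq|o-x|+|x-y_i|-2\delta\geq|o-x|+\|z\|$. $\square$

\begin{definition}
Let $U\subset G-\{1\}$ be a finite set, whose elements we call {\em letters}. The set $U$ is {\em aligned} if two of its letters do not commute, and some non-degenerate oriented segment lies on all the axes $\Ax(u)$, $u\in U$, with the positive orientation.

Let $C\subset G$. There is an {\em arrow} $g\to gu$ in $C$, labelled $u$, whenever $u\in U$ and $g,gu\in C$. An element of $C$ is a {\em source} if it has no incoming arrow, and a {\em sink} if it has no outgoing arrow. A finite non-empty set $C$ is a {\em $U$-trap} if $gU\subset C$ for every source $g$, and $gU^{-1}\subset C$ for every sink $g$.
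\end{definition}

\begin{lemma}\label{trap}
If $(A,D)$ is a bad pair, then the subgroup $\langle D^{-1}D\rangle$ is generated by an aligned set $U$ for which a $U$-trap exists.
\end{lemma}

{\em Proof.} Fix $o\in T$. Choose $g_+,g_-\in A$ with $|g_+^{-1}o-g_-^{-1}o|$ maximal, and let $p$ be the midpoint of $[g_+^{-1}o,g_-^{-1}o]$. Let $s_+\neq s_-$ be the directions at $p$ containing $g_+^{-1}o$ and $g_-^{-1}o$. By maximality, $|g^{-1}o-p|\leq|g_\pm^{-1}o-p|$ for all $g\in A$. Equivalently,
\begin{equation}\label{far}
|g_\pm^{-1}o-ap|\leq|g_\pm^{-1}o-p|\qquad\text{for all }a\in g_\pm^{-1}A .
\end{equation}
In particular $ap\in s_\pm$ for all $a\in g_\pm^{-1}A-\{1\}$.

\smallskip
{\em Step 1: the set $Dp$ lies in a segment.} Say that $d\in D$ {\em sees} a direction $s$ at $p$ if $d^{-1}Dp$ meets $s$. If $d$ does not see $s_\pm$, it is private for $g_\pm$. So at most one element of $D$ fails to see $s_+$, and at most one fails to see $s_-$. If $dp$ is an endpoint of the convex hull of $Dp$, then $d$ sees only one direction. The hull therefore has only two endpoints, and it is a segment.

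We can thus write $D=\{d_0,\dots,d_m\}$, with the points $d_jp$ in order along this segment, so that $d_0$ sees only $s_+$ and $d_m$ sees only $s_-$. Every other $d_j$ sees exactly $s_+$ and $s_-$. Put $u_j=d_{j-1}^{-1}d_j$ and $U=\{u_1,\dots,u_m\}$. This set generates the non-cyclic group $\langle D^{-1}D\rangle$, so two of its letters do not commute.

\smallskip
{\em Step 2: $u_jp\in s_+$ and $u_j^{-1}p\in s_-$ for all $j$.} We have $u_1p\in s_+$. For $0<j<m$, one of the points $u_j^{-1}p$, $u_{j+1}p$ is in $s_+$ and the other is in $s_-$. Also $u_m^{-1}p\in s_-$. By induction, it is enough to exclude that $u_jp$ and $u_j^{-1}p$ both lie in $s_+$ for some $j<m$.

Suppose that they do. The element $d_m$ is private for $g_+$, so $d_{j-1}$ and $d_j$ are not. Hence $g_+^{-1}A-\{1\}$ contains elements $a_1=d_{j-1}^{-1}d_k$ and $a_2=d_j^{-1}d_l$. Since $a_1p$ and $a_2p$ are in $s_+$, we have $k\geq j$ and $l\leq j-1$. Thus $u_jp\in[p,a_1p]$ and $u_j^{-1}p\in[p,a_2p]$, and Lemma \ref{convex} contradicts (\ref{far}).

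By (T1), all the axes $\Ax(u_j)$ now pass through $p$, from $s_-$ to $s_+$. So $U$ is aligned.

\smallskip
{\em Step 3: the trap.} Let
$$C=\{hd_j:\ h\in G,\text{ and }hd_k,hd_l\in A\text{ for some }k\leq j\leq l\}.$$
This set is finite and contains $A$. An element $hd_j$ of $C-A$ has $k<j<l$, so it is neither a source nor a sink.

Let $g\in A$ be a source. If $gd_j^{-1}d_k\in A$ with $k<j$, then $gu_j^{-1}\in C$, which is excluded. Hence $d_m$ is private for $g$. For $j<m$ the element $d_j$ is then not private, so $gd_j^{-1}d_l\in A$ for some $l>j$. This gives $gu_{j+1}\in C$. Thus $gU\subset C$. The argument for sinks is symmetric. $\square$

\subsection{The Euclidean algorithm.}

The next lemma does not involve the tree.

\begin{lemma}\label{euclid}
Let $|U|\geq2$ and $v\in U$, and put $U'=\{v\}\cup\{v^{-1}u:u\in U,\ u\neq v\}$. If there is a $U$-trap, there is a $U'$-trap.
\end{lemma}

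{\em Proof.} Let $C$ be a $U$-trap. Let $C_{\rm in}$ and $C_{\rm out}$ be the sets of elements of $C$ that have an incoming arrow and an outgoing arrow, respectively. Put $C'=C_{\rm in}\cup C_{\rm out}v$, a finite non-empty set. Arrows in $C'$ refer to $U'$. We have:

\smallskip
(a) an arrow $g\to gu$ in $C$, with $u\neq v$, gives an arrow $gv\to gu$ in $C'$;

(b) if $g\in C_{\rm in}\cap C_{\rm out}$, there is an arrow $g\to gv$ in $C'$.

\smallskip
Let $y$ be a source of $C'$ and let $g=yv^{-1}$. By (a), an arrow of $C$ that ends at $y$ has label $v$. So $g\in C_{\rm out}$, whether $y\in C_{\rm in}$ or $y\in C_{\rm out}v$. By (b), $g$ is a source of $C$. Hence $yv^{-1}u=gu\in C_{\rm in}\subset C'$ for all $u\in U$; in particular $y\in C$. If $y$ were a sink of $C$, it would have an incoming arrow with a label other than $v$. So $y\in C_{\rm out}$ and $yv\in C'$. Thus $yU'\subset C'$.

Let $y$ be a sink of $C'$ and let $g=yv^{-1}$. By (a), an arrow of $C$ that starts at $g$ has label $v$. So $y\in C_{\rm in}$ in all cases. By (b), $y$ is a sink of $C$. Hence $yu^{-1}\in C_{\rm out}$, and $y(v^{-1}u)^{-1}\in C'$, for all $u\in U$; in particular $g\in C$. If $g$ were a source of $C$, it would have an outgoing arrow with a label other than $v$. So $g\in C_{\rm in}\subset C'$. Thus $yU'^{-1}\subset C'$. $\square$

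\medskip
Let $U$ be aligned. If two axes share a segment longer than the sum of the translation lengths, the commutator fixes a point, and the two elements commute. In a Cayley tree it follows that:

\medskip
(T3) The intersection of the axes $\Ax(u)$, $u\in U$, is a segment $I=[q_-,q_+]$.

\medskip
We orient $I$ positively from $q_-$ to $q_+$, and denote its length by $L=L(U)>0$.

\begin{lemma}\label{shorten}
Let $U$ be aligned, with $\|u\|\leq L$ for all $u\in U$. Then the letters have distinct translation lengths. If $v$ is the shortest letter, the set $U'$ of Lemma \ref{euclid} is aligned, and $\|v^{-1}u\|=\|u\|-\|v\|$ for $u\neq v$.
\end{lemma}

{\em Proof.} The point $uq_-$ is the point of $I$ at distance $\|u\|$ from $q_-$. As the action is free, $\|u\|$ determines $u$. In particular $\|v\|<L$, so $J=[q_-,v^{-1}q_+]$ is a non-degenerate subsegment of $I$, and $vJ\subset I$. On $\Ax(u)$, the segment $uJ$ is ahead of $vJ$ by $\|u\|-\|v\|$. Apply $v^{-1}$ and use (T2): $J$ is a positively oriented segment of $\Ax(v^{-1}u)$, and $\|v^{-1}u\|=\|u\|-\|v\|$. Finally, $U'$ generates the same non-abelian group as $U$. $\square$

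\subsection{Long letters and the end of the proof.}

For a letter $u$ of an aligned set, let $\theta_+(u)$ be the direction at $q_+$ containing $uq_+$, and let $\theta_-(u)$ be the direction at $q_-$ containing $u^{-1}q_-$. These directions do not meet $I$. By the definition of $I$, neither $\theta_+$ nor $\theta_-$ is constant on $U$.

Let $w=u_1\cdots u_k$, with $k\geq1$, be a positive word in $U$. The segment $[q_-,uq_+]$ begins with $I$ and ends with $uI$. So the segments $u_1\cdots u_{j-1}[q_-,u_jq_+]$ overlap consecutively, with matching orientations, in translates of $I$. Their union is therefore the segment $[q_-,wq_+]$. It ends with $wI$, and $|q_--wq_-|=\sum\|u_j\|=\|w\|$. In particular $w\neq1$, and
\begin{equation}\label{pos}
wq_-\in I\ \text{ if }\|w\|\leq L,\qquad wq_-\in\theta_+(u_1)\ \text{ if }\|w\|>L .
\end{equation}
If $\|w\|=L$, then $wq_-=q_+$ and $wI$ leaves $q_+$ in the direction $\theta_+(u_1)$. Replacing $U$ by $U^{-1}$ exchanges $q_+$ with $q_-$ and sources with sinks, and gives the symmetric statements.

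\begin{lemma}\label{long}
Let $U$ be aligned. There is no $U$-trap in either of the following cases.\\
(A) Some letter $u_0$ satisfies $\|u_0\|>L$.\\
(B) Some letter $u_0$ satisfies $\|u_0\|=L$, and each of $\theta_+$, $\theta_-$ takes at least three values.
\end{lemma}

Case (B) is used only in the Appendix.

\medskip
{\em Proof.} Let $C$ be a $U$-trap. The {\em switch} of a source $g$ is the point $gq_+$, and the {\em switch} of a sink $g$ is $gq_-$. Positive words are non-trivial, so any path that follows the arrows ends at a sink, and any path that follows them backwards ends at a source. Fix $o\in T$, and let $x$ be a switch farthest from $o$. Then:

\smallskip
$(*)$ a direction at $x$ that does not contain $o$ contains no switch.

\smallskip
By symmetry, and after translating $C$ and $o$, we may assume that $1$ is a source and $x=q_+$. Every $u\in U$ then belongs to $C$. Following arrows from $u$, we reach a sink $w_u$, which is a positive word beginning with $u$.

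We claim that some $w_u$ has switch $x$. If $o\notin\theta_+(u_0)$, take $u=u_0$. Then $w_uq_-\in\{x\}\cup\theta_+(u_0)$, because $\|w_u\|\geq L$, and $(*)$ gives $w_uq_-=x$. If $o\in\theta_+(u_0)$, take $u$ with $\theta_+(u)\neq\theta_+(u_0)$. By (\ref{pos}), $w_uq_-\in I\cup\theta_+(u)$, and $(*)$ again gives $w_uq_-=x$. So there is a sink $\tau$, which is a positive word, with $\tau q_-=q_+=x$.

\smallskip
(A) Put $z=u_0\tau^{-1}$. Then $zx=u_0q_-\neq x$, so $z\neq1$. The switch $y_1=w_{u_0}q_-$ satisfies $zx\in[x,y_1]$, because $L<\|u_0\|\leq\|w_{u_0}\|$. Since $\tau$ is a sink, $\tau u_0^{-1}\in C$. Following arrows backwards from it, we reach a source with switch $y_2$. Symmetrically, $[x,y_2]$ contains the point $\tau u_0^{-1}q_+=z^{-1}x$. By Lemma \ref{convex}, $y_1$ or $y_2$ is farther from $o$ than $x$, a contradiction.

\smallskip
(B) The segments $I$ and $\tau I$ leave $x$ in different directions. The source $1$ and the sink $\tau$ play symmetric roles, so we may assume that $o$ is not in the direction of $I$. Choose $u$ so that $\theta_+(u)$ does not contain $o$ and is not the direction of $\tau I$. By (\ref{pos}) and $(*)$, $w_uq_-=x=\tau q_-$. The action is free, so $w_u=\tau$. But $w_uI$ leaves $x$ in the direction $\theta_+(u)$, a contradiction. $\square$

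\medskip
{\em Proof of Theorem \ref{up}.} Suppose first that $G$ is free, and let $T$ be a Cayley tree. A bad pair gives an aligned set $U$ with a trap, by Lemma \ref{trap}. By Lemma \ref{long} (A), all its letters satisfy $\|u\|\leq L$. Lemmas \ref{euclid} and \ref{shorten} give another aligned set with a trap, for which the positive integer $\sum\|u\|$ is smaller. This cannot be repeated indefinitely.

Now let $G$ be a surface group and let $(A,D)$ be a bad pair. After left translations we may assume that $1\in A\cap D$. Let $H=\langle D\rangle$. Then $(A\cap H,D)$ is a bad pair in $H$. So $H$ is not free, and it is the group of a closed hyperbolic surface. We may therefore assume that $G=H$. If $\chi(G)=-1$, the contradiction is obtained in the Appendix.

In all other cases $H_1(G;\mathbb R)$ has dimension at least $3$, and it is affinely spanned by the image of $D$. Choose a facet of the convex hull of this image. It defines a non-zero homomorphism $\varphi:G\to\mathbb R$ such that the set $D_0$ of points of $D$ where $\varphi$ is minimal spans an affine space of dimension at least $2$. So $D_0$ is not cyclic. Let $A_0$ be the set of points of $A$ where $\varphi$ is maximal. Each of $A_0$, $D_0$ lies in a coset of the free group $\ker\varphi$. By the free case, there are $g\in A_0$ and two elements $d\in D_0$ with $g^{-1}A_0\cap d^{-1}D_0=\{1\}$. Since $\varphi\leq0$ on $g^{-1}A$ and $\varphi\geq0$ on $d^{-1}D$, we have $g^{-1}A\cap d^{-1}D=g^{-1}A_0\cap d^{-1}D_0$. So $g$ has two private elements, a contradiction. $\square$

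\section{Cycles and the sparsity property.}

For a finite graph $Y$, let $e(Y)$ be its number of edges and let $c(Y)=\dim H_1(Y;\FF)$.

\begin{definition}
A $2n$-regular graph is {\em sparse} if every finite subgraph $Y$ with at least one edge satisfies $e(Y)\geq(2n-1)\,c(Y)+1$.
\end{definition}

We return to the notation of section 2.

\begin{theorem}\label{sparse}
If $\{x_1,\dots,x_n\}$ generates $\Gamma$ and is not minimal geometric, then its Cayley graph $\mathcal G$ is sparse.
\end{theorem}

Theorem \ref{up} will control the labels $i$ for which $D_i$ is not cyclic. We first study the other labels.

\subsection{Cyclic labels.}

Let $J$ be the set of labels $i$ for which $D_i$ is cyclic, say $D_i\subset d_i\langle y_i\rangle$. Since $r_i\in\Delta$, we can write
\begin{equation}\label{fact}
r_i=(y_i-1)f_i,\qquad f_i\in\FF[\langle y_i\rangle]\,d_i^{-1}\qquad(i\in J).
\end{equation}
Modulo $\Delta^2$, $r_i$ is a scalar multiple of $y_i-1$. By Lemma \ref{exact} (item 3), the elements $y_i$, $i\in J$, are linearly independent in $H_1(\Gamma;\FF)$.

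\begin{lemma}\label{allcyclic}
If all the $D_i$ are cyclic, then $\{x_1,\dots,x_n\}$ is minimal geometric.
\end{lemma}

{\em Proof.} Let $\eta=(y_1-1,\dots,y_n-1)$ and $P=\mathrm{diag}(f_1,\dots,f_n)$, so that $r=\eta P$. By Lemma \ref{exact} (item 3), $\eta=rQ$ for some matrix $Q$ over $R$. Then $r(QP-\mathrm{Id})=0$. By item 2, there is a row vector $\nu$ such that $QP-\mathrm{Id}=\xi\nu$. Consider the left module
$$M=R^n/R^nP=\bigoplus_jR/Rf_j .$$
Let $\bar\nu$ and $\bar e_i$ be the images in $M$ of $\nu$ and of the $i$-th basis vector. The $i$-th row of the last matrix identity gives
\begin{equation}\label{cob}
(x_i-1)\bar\nu=\bar e_i .
\end{equation}

By (\ref{fact}), the vector space $M$ is the direct sum of the spaces
$$\FF[\gamma\langle y_j\rangle d_j^{-1}]\ /\ \FF[\gamma\langle y_j\rangle]f_j ,$$
indexed by the pairs $(j,\gamma\langle y_j\rangle)$. The group $\Gamma$ permutes these summands, and acts on the index set with cyclic stabilisers. Each $\bar e_i$ lies in a single summand.

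Suppose that $\bar\nu$ has a non-zero component at an index $\iota$. By Lemma \ref{indep}, $x_1$ and $x_2$ freely generate a free group. So for $i=1$ or $i=2$ the indices $x_i^k\iota$, $k\in\mathbb Z$, are distinct. Let $k_0$ and $k_1$ be the least and the greatest $k$ such that $\bar\nu$ has a non-zero component at $x_i^k\iota$. Then $(x_i-1)\bar\nu$ has non-zero components at $x_i^{k_0}\iota$ and at $x_i^{k_1+1}\iota$. This contradicts (\ref{cob}).

Hence $\bar\nu=0$, all the $\bar e_i$ vanish, and $M=0$. Each $f_id_i$ is therefore a unit of the Laurent polynomial ring $\FF[\langle y_i\rangle]$, that is, a monomial. So $|D_i|=2$ for all $i$, and Lemma \ref{quad} applies. $\square$

\medskip
Let $A\subset\Gamma$ be finite and non-empty. We say that the edge $(h,i)$ {\em isolates} $g\in A$ if $A\cap hD_i=\{g\}$.

\begin{lemma}\label{leaf}
Assume that $1\leq|J|\leq n-1$. Then some $g\in A$ is isolated by at least $2|J|-1$ edges with labels in $J$.
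\end{lemma}

{\em Proof.} By Lemma \ref{indep}, the $y_i$, $i\in J$, are a basis of a free group $H$. A translate $hD_i$ that contains $g$ is contained in $g\langle y_i\rangle$. So we may restrict to one coset of $H$, and assume that $1\in A\subset H$. If $A=\{1\}$, then $1$ is isolated by $\sum_{i\in J}|D_i|\geq2|J|$ edges.

Otherwise let $g\in A$ be a longest reduced word in the basis, and let $y_j^{\pm1}$ be its last letter. For $i\in J-\{j\}$ we have $A\cap g\langle y_i\rangle=\{g\}$, so $g$ is isolated by $|D_i|\geq2$ edges of label $i$. Along the coset $g\langle y_j\rangle$, all the other points of $A$ are on one side of $g$. Some translate of $D_j$ contains $g$ and has all its other points on the opposite side. This gives one more edge. $\square$

\subsection{Counting the edges.}

{\em Proof of Theorem \ref{sparse}.} Let $Z\subset R$ be a finite-dimensional subspace and let $E$ be a set of labels. Let $e_E(Z)$ be the number of edges with label in $E$ that occur in at least one cycle $zr$, $z\in Z$.

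Suppose that $Z\neq0$, and let $A$ be the union of the supports of its elements. For $g\in A$, the subspace $Z_g=\{z\in Z:z(g)=0\}$ has codimension one. By (\ref{coef}), an edge that isolates $g$ has coefficient $z(g)$ in $zr$, for every $z\in Z$. It is thus counted for $Z$ and not for $Z_g$. So if $g$ is isolated by $k$ edges with labels in $E$, then
$$e_E(Z)\geq e_E(Z_g)+k .$$

For $i\notin J$, Theorem \ref{up} allows us to take $E=\{i\}$ and $k=2$. By induction on the dimension,
\begin{equation}\label{e1}
e_{\{i\}}(Z)\geq2\dim Z\qquad(i\notin J).
\end{equation}
By Lemma \ref{allcyclic}, $|J|\leq n-1$. If $J\neq\emptyset$, Lemma \ref{leaf} allows us to take $E=J$ and $k=2|J|-1$. When $\dim Z=1$ we have $e_J(Z)\geq2|J|$, by Lemma \ref{exact} (item 4). By induction,
\begin{equation}\label{e2}
e_J(Z)\geq(2|J|-1)\dim Z+1\qquad(Z\neq0).
\end{equation}
This inequality is trivially true when $J=\emptyset$.

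Now let $Y$ be a finite subgraph with at least one edge. There is nothing to prove if $c(Y)=0$. Otherwise let $Z$ be the set of $z\in R$ such that $zr$ is supported in $Y$. By Lemma \ref{exact} (item 1), $\dim Z=c(Y)$. Adding (\ref{e2}) to the $n-|J|$ inequalities (\ref{e1}) gives $e(Y)\geq(2n-1)c(Y)+1$. $\square$

\section{From sparsity to entropy.}

\subsection{Balls in a sparse graph.}

\begin{proposition}\label{rec}
Let $B_m$ be the number of vertices at distance at most $m$ from a base vertex, in a connected sparse $2n$-regular graph. For all $m\geq n$,
$$B_m\geq(2n-2)(B_{m-1}+\dots+B_{m-n+1})+2n .$$
\end{proposition}

{\em Proof.} The {\em level} of a vertex is its distance to the base vertex. For each vertex of level $j\geq1$, choose an edge joining it to a vertex of level $j-1$. These edges form a spanning tree. Call the remaining edges {\em extra}. Let $N_j$ be the number of ends of extra edges that are at level at most $j$. There are $2nB_j$ ends of edges at level at most $j$, and $(B_j-1)+(B_{j+1}-1)$ of them belong to the tree. Hence
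\begin{equation}\label{Nj}
N_j=(2n-1)B_j-B_{j+1}+2 .
\end{equation}

Put $k=m-n+1\geq1$. Consider the extra edges with an end at level at most $m-1$, and let $c$ be their number. Let $Y$ be the union of these $c$ edges, of the tree paths from their ends to the base vertex, and of the whole tree up to level $k$. Then $c(Y)=c$.

An end at level $l\leq m$ contributes at most $\max(l-k,0)$ tree edges above level $k$, and
$$\max(l-k,0)=(n-1)-\#\{j:\ k\leq j\leq m-1,\ l\leq j\}.$$
Summing over the $2c$ ends, we obtain
$$e(Y)\leq(B_k-1)+c+2c(n-1)-\sum_{j=k}^{m-1}N_j .$$
Sparsity gives $e(Y)\geq(2n-1)c+1$. The terms in $c$ cancel, and $\sum_{j=k}^{m-1}N_j\leq B_k-2$. By (\ref{Nj}), this sum equals
$$(2n-2)\sum_{j=k}^{m-1}B_j+B_k-B_m+2(n-1),$$
and the result follows. $\square$

\subsection{Adding generators to a geometric presentation.}

This paragraph is needed only for the cases of equality. Let $X_0$ be minimal geometric. We write $|g|$ for its word length and $S(m)$ for its sphere of radius $m$.

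\begin{lemma}\label{concat}
There is a permutation $a\mapsto a^*$ of the $2n$ letters of $X_0^{\pm1}$ with the following property: a geodesic word ending with $a$, followed by a geodesic word beginning with $a^*$, is geodesic. For all $g,h\in\Gamma$ there is $u\in S(3)$ with $|guh|=|g|+3+|h|$.
\end{lemma}

{\em Proof.} Give $\Sigma$ the hyperbolic metric for which the polygon dual to the presentation is a regular $2n$-gon $\Pi$ with angles $\pi/n$. Its area is $2\pi(n-2)$. The tiles $g\Pi$ cover $\mathbb H^2$, and the union of their sides is a union of complete geodesics, the {\em walls}. The length $|g|$ is the number of walls separating $\Pi$ from $g\Pi$. A word is geodesic exactly when it crosses no wall twice.

Let $a^*$ be the letter such that $\Pi\cap a^*\Pi$ is the side opposite to $\Pi\cap a^{-1}\Pi$. Let $W$ and $W'$ be the walls through these two sides. Their common perpendicular $\sigma$ cuts $\Pi$ in half. We must show that no wall $V$ separates $\Pi$ both from a tile beyond $W$ and from a tile beyond $W'$. If it did, a segment joining the interiors of these two tiles would cross $W$ and $W'$ on the far side of $V$. So $V$ would cross $W$ and $W'$, and it does not meet $\sigma$. The lines $W,V,W'$ and the segment $\sigma$ would then bound a quadrilateral with two right angles, hence of area less than $\pi$. But this quadrilateral contains half of $\Pi$, which has area $\pi(n-2)\geq\pi$.

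For the last statement, let a geodesic word for $g$ end with $a$, and let one for $h$ begin with $b^*$; if $g$ or $h$ is trivial, choose the corresponding letter arbitrarily. Take for $u$ a reduced word of length $3$ beginning with $a^*$ and ending with $b$. It is geodesic because the girth is at least $6$. $\square$

\begin{lemma}\label{strict}
Let $X\supset X_0$ be finite and contain an element $x$ with $|x|\geq2$. Then $|B_X(m)|>b_m$ for all $m\geq1$, and $\hv(\Gamma,X)>\log\lambda_n$.
\end{lemma}

{\em Proof.} By Lemma \ref{concat}, a geodesic word for $x$ can be prolonged geodesically by $m-1$ letters. This gives an element of $B_X(m)-B_{X_0}(m)$.

By hyperbolicity there is an integer $\delta$ such that two $X_0$-geodesics with the same endpoints are $\delta$-close at equal times. Joining $2\delta+1$ copies of $x$ by Lemma \ref{concat}, we get an element $z$ with $|z|_X\leq|z|-2\delta-1$. Put $\ell=|z|+6$.

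For each $g\in S(N\ell)$ fix an $X_0$-geodesic from $1$ to $g$, and cut it into $N$ blocks of length $\ell$. Call a block {\em short} if the $X$-distance between its endpoints is less than $\ell$. Fix $i\in\{1,\dots,N\}$. By Lemma \ref{concat}, each pair $(g_1,g_2)\in S((i-1)\ell)\times S((N-i)\ell)$ gives an element $g=g_1uzu'g_2\in S(N\ell)$, with $u,u'\in S(3)$. The endpoints of the $i$-th block of $g$ are $\delta$-close to $g_1$ and to $gg_2^{-1}$. So this block is short, and $g$ arises from at most $b_\delta^2$ pairs. Moreover
$$|S((i-1)\ell)|\cdot|S(\ell)|\cdot|S((N-i)\ell)|\geq|S(N\ell)| .$$
Hence the $i$-th block is short for a proportion at least $\kappa=1/(b_\delta^2|S(\ell)|)$ of $S(N\ell)$.

By averaging, a proportion at least $\kappa/2$ of $S(N\ell)$ has at least $\kappa N/2$ short blocks. These elements have $X$-length at most $N(\ell-\kappa/2)$. Letting $N\to\infty$ gives $(\ell-\kappa/2)\,\hv(\Gamma,X)\geq\ell\log\lambda_n$. $\square$

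\subsection{Proof of the main theorems.}

The growth series of a minimal geometric generating set is ([CW], [FP], see also [BC])
$$\sum_{m\geq0}|S(m)|\,t^m=\frac{1+2t+\dots+2t^{n-1}+t^n}{1-(2n-2)(t+\dots+t^{n-1})+t^n}.$$
Dividing by $1-t$, we get, for $m\geq n$,
\begin{equation}\label{std}
b_m=(2n-2)(b_{m-1}+\dots+b_{m-n+1})+2n-b_{m-n}.
\end{equation}

{\em Proof of Theorems \ref{main} and \ref{balls}.} Suppose first that $X$ contains a minimal geometric generating set. Then either $X$ is minimal geometric itself, or Lemma \ref{strict} applies. In both cases the two theorems hold.

Suppose now that it does not. Choose $x_1,\dots,x_n\in X$ that form a basis of $H_1(\Gamma;\FF)$. Let $\mathcal G$ be the Cayley graph of the subgroup they generate, and let $B_m\leq|B_X(m)|$ be the size of its balls. By Lemma \ref{indep}, either $\mathcal G$ is a tree or Theorem \ref{sparse} applies. In both cases $\mathcal G$ is sparse, with girth at least $2n$.

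For $m\leq n-1$, both $B_m$ and $b_m$ equal the size of a ball in the $2n$-regular tree. For $m\geq n$, Proposition \ref{rec} and (\ref{std}) give, by induction,
$$B_m\geq b_m+b_{m-n}>b_m .$$
Proposition \ref{rec} also gives $B_m\geq\varepsilon\mu_n^m$ for all $m$, for some $\varepsilon>0$. So $\hv(\Gamma,X)\geq\log\mu_n$. Finally, the polynomial $p$ that defines $\mu_n$ satisfies $\lambda_np(\lambda_n)=-1$. Thus $p(\lambda_n)<0$, and $\lambda_n<\mu_n$. $\square$

\medskip
Sparsity also determines the least isoperimetric constant. For a finite non-empty set $A\subset\Gamma$, let $\partial_XA$ be the set of edges of the simple Cayley graph of $X$ with exactly one end in $A$.

\begin{corollary}\label{cheeger}
For every finite generating set $X$ of $\Gamma$, $\ \inf_A|\partial_XA|/|A|\geq2\sqrt{n(n-2)}$. Equality holds when $X$ is minimal geometric.
\end{corollary}

{\em Proof.} For the regular hyperbolic tiling by $p$-gons with vertices of degree $q$, the infimum is $(q-2)\sqrt{1-\frac4{(p-2)(q-2)}}$, by [HJL] and [HS]. For $p=q=2n$ this is $2\sqrt{n(n-2)}$. This settles the case where $X$ contains a minimal geometric generating set.

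Otherwise, as above, the Cayley graph of $X$ has a sparse $2n$-regular spanning subgraph. Suppose that $A$ spans $e$ edges of this subgraph. Then $e\geq(2n-1)(e-|A|)$, so
$$|\partial_XA|\geq2n|A|-2e\geq\Big(2n-2-\frac1{n-1}\Big)|A| .$$
The square of this constant is $4n(n-2)+(n-1)^{-2}$. $\square$

\subsection{Two examples.}

For the orientable surface of genus two, $n=4$. The least growth rate over all finite generating sets is
$$\lambda_4=\frac{3+\sqrt{17}+\sqrt{22+6\sqrt{17}}}2=6.9798\dots,$$
which is the value found in [Los] for geometric presentations. The lower bound of [FKT] is $19/3$ in this case. Every set of four generators that is not geometric has growth rate at least $\mu_4=6.9823\dots$

For the group $\langle a,b,c\mid a^2b^2c^2\rangle$, the least growth rate is $\lambda_3=(5+\sqrt{21})/2$, and $\mu_3=2+2\sqrt2$.

\section{Appendix: The surface of Euler characteristic $-1$.}

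It remains to exclude a bad pair $(A,D)$ with $\langle D^{-1}D\rangle=G$, when $G$ is the surface group with $\chi(G)=-1$. This case arises only when $n=3$. We use a free action of $G$ on a non-archimedean tree. The existence of such an action is known [GS]. It comes from Bass's construction for HNN extensions [Ba], which we spell out because we need its details. For $\Lambda$-trees, see [Ch].

\medskip
{\bf The tree.} Let $F$ be the free group on $c,y$, and let $\alpha=c^{-1}y$ and $\beta=cy$. Then
$$G=\langle F,t\mid t\alpha t^{-1}=\beta\rangle ,$$
since this relation can be written $t\alpha t^{-1}\alpha^{-1}=c^2$. Let $\Lambda=\mathbb R\omega\oplus\mathbb R$, ordered so that $\omega$ exceeds every real number. A length is {\em finite} if it is real, and {\em infinite} otherwise.

For each coset $gF$ take a copy of the Cayley tree of $F$, with vertex set $gF$. We call it a {\em piece}. For each coset $g\langle\beta\rangle$ take a copy of $\{s\omega+s':0\leq s\leq1,\ s'\in\mathbb R\}$, called a {\em rail}. Identify its part $s=0$ with the line through $g\langle\beta\rangle$ in the piece $gF$, placing $g\beta^j$ at $2j$. Identify its part $s=1$ with the line through $gt\langle\alpha\rangle$ in the piece $gtF$, placing $gt\alpha^j$ at $\omega+2j$. Up to a translation of the rail, this does not depend on the choice of $g$, because $\beta t=t\alpha$. The part $0<s<1$ is called a {\em bridge}. In the positive direction, a rail reads
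$$\cdots c\,y\,c\,y\cdots\quad(\text{bridge})\quad\cdots c^{-1}y\,c^{-1}y\cdots$$

The ends of a piece that carry a bridge are those whose reduced words end in $(cy)^\infty$ or in $(y^{-1}c)^\infty$. Each of them carries exactly one bridge. So the result is a $\Lambda$-tree $T$, on which $G$ acts by isometries. Note that the two outer ends of a rail carry no bridge.

Identifying points at finite distance gives the Bass-Serre tree $\overline T$. The stabiliser of a piece acts freely on it. The stabiliser of a bridge is cyclic, and translates its rail. So the action on $T$ is free. Since $\Lambda=2\Lambda$, segments have midpoints and there are no inversions. Thus (T1) and (T2) hold.

The cyclic words $\alpha^{\pm1}$, $\beta^{\pm1}$ have eight subwords of length two, and these are all different. Hence:

\medskip
(R) Two distinct rails that meet do so in a single vertex or a single edge of a piece.

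\medskip
If $u\neq1$ and $\|u\|$ is finite, then $u$ stabilises a piece. If an end of its axis in that piece carries a bridge, then $u$ stabilises this bridge. So $\Ax(u)$ is either a rail, or a line in a piece whose ends carry no bridge. In both cases it cannot be prolonged in $T$.

\begin{lemma}
Property (T3) holds in $T$, and the endpoints of $I$ are vertices of pieces.
\end{lemma}

{\em Proof.} Let $u,u'$ be non-commuting letters of an aligned set. Suppose that $\Ax(u)\cap\Ax(u')$ contains a terminal ray of $\Ax(u)$. If $\|u\|$ is finite, this ray cannot be prolonged, so it is also a terminal ray of $\Ax(u')$, and $\|u'\|$ is finite. Whether $\|u\|$ is finite or not, the ray therefore contains a segment longer than $\|u\|+\|u'\|$. Then $u$ and $u'$ commute, which is excluded.

So both axes continue beyond their intersection, in both directions, and the intersection is a segment. Axes are closed subtrees, so $I$ is a segment too. Its endpoints are branch points of $T$, hence vertices. $\square$

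\medskip
Lemmas \ref{convex} to \ref{long} therefore apply to $T$.

\medskip
{\em End of the proof of Theorem \ref{up}.} By Lemma \ref{trap}, there is an aligned set $U$ that generates $G$ and has a trap. Each translation length has the form $k\omega+s$, where the integer $k\geq0$ is the translation length in $\overline T$. Among all such sets $U$, choose one for which the sum of these integers is minimal.

By Lemma \ref{long} (A), $\|u\|\leq L$ for all $u\in U$. By Lemmas \ref{euclid} and \ref{shorten} and minimality, the shortest letter $v$ has finite translation length. If $L$ were finite, all the letters would fix the image of $q_-$ in $\overline T$, and they could not generate $G$. So $L$ is infinite. It follows that $\Ax(v)$ is a rail $\mathcal R$, and that $I$ contains its bridge. Replacing $U$ by $U^{-1}$ if necessary, we assume that $I$ is oriented like $\mathcal R$.

The letters of finite translation length lie in the cyclic stabiliser of this bridge. Since $G$ has rank $3$, at least two letters have infinite translation length. For such a letter $w$ we have $w\mathcal R\neq\mathcal R$. The segment $I\cap wI=[wq_-,q_+]$ lies in $\mathcal R\cap w\mathcal R$ and has length $L-\|w\|$. By (R), this length is $0$ or $1$. Distinct letters have distinct translation lengths, so there are letters $w_0$ and $w_1$ with $\|w_0\|=L$ and $\|w_1\|=L-1$.

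The element $w_1$ maps the first edge of $I$ to the last one, preserving the orientation. These two edges therefore read the same letter, which must be $y$. So $I$ reads
$$y\,c\,y\,c\cdots\quad(\text{bridge})\quad\cdots c^{-1}y\,c^{-1}y .$$
After $q_+$, the axes of $v$, $w_0$ and $w_1$ continue with edges that read $c^{-1}$, $y$ and $c$ respectively. They arrive at $q_-$ along edges that read $c$, $y$ and $c^{-1}$ respectively. Thus $\theta_+$ and $\theta_-$ each take at least three values. This contradicts Lemma \ref{long} (B). $\square$

\bigskip
{\bf References.}

\medskip
[AJLM] Ll. Alsed\`a, D. Juher, J. Los, F. Ma\~nosas. {\em Volume entropy for minimal presentations of surface groups in all ranks.} arXiv:1407.1648.

[Ba] H. Bass. {\em Group actions on non-archimedean trees.} In Arboreal group theory, Math. Sci. Res. Inst. Publ. 19, Springer (1991), 69--131.

[BC] L. Bartholdi, T. Ceccherini-Silberstein. {\em Salem numbers and growth series of some hyperbolic graphs.} Geom. Dedicata {\bf 90} (2002), 107--114.

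[BCG] G. Besson, G. Courtois, S. Gallot. {\em Minimal entropy and Mostow's rigidity theorems.} Ergodic Theory Dynam. Systems {\bf 16} (1996), 623--649.

[Bow] B. Bowditch. {\em A variation on the unique product property.} J. London Math. Soc. {\bf 62} (2000), 813--826.

[Ch] I. Chiswell. {\em Introduction to $\Lambda$-trees.} World Scientific (2001).

[CW] J. Cannon, Ph. Wagreich. {\em Growth functions of surface groups.} Math. Ann. {\bf 293} (1992), 239--257.

[De] T. Delzant. {\em Sur l'anneau d'un groupe hyperbolique.} C. R. Acad. Sci. Paris {\bf 324} (1997), 381--384.

[dlH] P. de la Harpe. {\em Topics in geometric group theory.} Chicago Lectures in Math. (2000).

[Dut] E. Dutra. {\em Nielsen equivalence in closed 2-orbifold groups.} arXiv:2004.09326.

[FKT] K. Fujiwara, S. Kim, R. Tanaka. {\em Small growth rates of free groups.} arXiv:2607.17444.

[FP] W. Floyd, S. Plotnick. {\em Growth functions for semi-regular tilings of the hyperbolic plane.} Geom. Dedicata {\bf 53} (1994), 1--23.

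[FS] K. Fujiwara, Z. Sela. {\em The rates of growth in a hyperbolic group.} Invent. Math. {\bf 233} (2023), 1427--1470.

[GS] A. Gaglione, D. Spellman. {\em Generalizations of free groups: some questions.} Comm. Algebra {\bf 22} (1994), 3159--3169.

[HJL] O. H\"aggstr\"om, J. Jonasson, R. Lyons. {\em Explicit isoperimetric constants and phase transitions in the random-cluster model.} Ann. Probab. {\bf 30} (2002), 443--473.

[HS] Y. Higuchi, T. Shirai. {\em Isoperimetric constants of $(d,f)$-regular planar graphs.} Interdiscip. Inform. Sci. {\bf 9} (2003), 221--228.

[Los] J. Los. {\em Volume entropy for surface groups via Bowen-Series like maps.} arXiv:0908.3537.

[Lou] L. Louder. {\em Nielsen equivalence in closed surface groups.} arXiv:1009.0454.

[We] C. Weinbaum. {\em On relators and diagrams for groups with one defining relation.} Illinois J. Math. {\bf 16} (1972), 308--322.

[Zie] H. Zieschang. {\em \"Uber die Nielsensche K\"urzungsmethode in freien Produkten mit Amalgam.} Invent. Math. {\bf 10} (1970), 4--37.

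\end{document}
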